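\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\bA}{\mathsf{A}}
\newcommand{\bB}{\mathsf{B}}
\newcommand{\bC}{\mathsf{C}}
\newcommand{\bD}{\mathsf{D}}
\newcommand{\bN}{\mathsf{N}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\Nor}{\mathsf{Nor}}
\newcommand{\Pc}{\mathrm{Pc}}
\newcommand{\minotimes}{\otimes_{\rm min}}
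\newcommand{\votimes}{\mathbin{\overline{\otimes}}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[Absence of Cartan subalgebras for Hecke von Neumann algebras]{Absence of Cartan subalgebras for Hecke von Neumann algebras of arbitrary Coxeter type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\cM_q$ be the Hecke von Neumann algebra of an arbitrary finite rank Coxeter system $(W,S)$ at an arbitrary positive multi-parameter $q$. We prove that $\cM_q$ has a Cartan subalgebra if and only if $W$ is amenable, and that $\cM_q$ is strongly solid if and only if $W$ does not contain $\mathbb{Z}\times\mathbb{F}_2$. If $(W,S)$ is irreducible then every non-injective corner of $\cM_q$ is prime.

These results follow from a structure theorem for normalizers of injective subalgebras. Its proof uses neither an approximation property of $\cM_q$ nor a free product decomposition. We show instead that the central states of an injective subalgebra on a boundary crossed product form a norm separable set, in which the normalizer has a fixed point.
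\end{abstract}

\maketitle

\section{Introduction}

Hecke von Neumann algebras deform the group von Neumann algebras of Coxeter groups. They originate in Dymara's work on the $L^2$-cohomology of buildings \cite{Dymara}, \cite{Davis}, and they occur as corners of the von Neumann algebras of groups acting on buildings, such as Kac--Moody groups over finite fields.

We recall the definition. Let $(W,S)$ be a Coxeter system and let $q=(q_s)_{s\in S}$ be positive numbers with $q_s=q_t$ whenever $s$ and $t$ are conjugate. The Hecke algebra is generated by self-adjoint elements $T_s$ which satisfy the braid relations of $W$ and
\[
T_s^2=1+p_sT_s,\qquad p_s=(q_s-1)/\sqrt{q_s}.
\]
Its canonical trace gives rise to a finite von Neumann algebra $\cM_q$. For $J\subseteq S$ we write $W_J$ for the subgroup generated by $J$ and $\cM_J$ for the von Neumann subalgebra generated by $T_s$, $s\in J$. The set of $s\in S\backslash J$ that commute with $J$ is denoted by $J^\perp$.

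Most of what is known about $\cM_q$ for non-amenable $W$ concerns right-angled systems. For these the center was computed by Garncarek \cite{Garncarek} and Raum--Skalski \cite{RaumSkalski}. Caspers \cite{Caspers} took up the question whether $\cM_q$, like the free group factors \cite{Voiculescu}, \cite{OzawaPopa}, has no Cartan subalgebra or is even strongly solid. He treated the hyperbolic right-angled systems and a class of non-hyperbolic ones. Strong solidity was later characterized for right-angled Coxeter groups \cite{BorstCaspers}, for graph products \cite{BCC}, and by Blufstein, Goldman and Oyakawa \cite{BGO} for all Coxeter groups at $q=1$. See \cite{Klisse}, \cite{BCW} for the related Akemann--Ostrand property.

These results on normalizers rest on the weak-$\ast$ completely bounded approximation property or on amalgamated free products. For general $(W,S)$ and $q$ neither is at hand. The approximation property is asked for in \cite[Problem 9.1]{BCW}. If all Coxeter exponents are finite then $W$ does not split, and the groups acting on the associated buildings often have property (T) \cite{DJ}, \cite{CLT}.

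Our main result describes normalizers of injective subalgebras for all Coxeter systems and all parameters. We write $\Nor_{\cM}(\cA)$ for the von Neumann algebra generated by the unitaries of $\cM$ that normalize $\cA$, and $\prec$ for Popa's intertwining.

\vspace{0.3cm}

\noindent {\bf Theorem A.} Let $p\in\cM_q$ be a projection and let $\cA\subseteq p\cM_qp$ be an injective von Neumann subalgebra such that $\cP=\Nor_{p\cM_qp}(\cA)$ is non-injective. Then there are a subset $J\subseteq S$ with $W_{J^\perp}$ non-amenable and a non-zero partial isometry $v\in\cM_q$ with $vv^\ast\in\cP$ such that
\[
\cA\prec\cM_J\qquad\textrm{and}\qquad v^\ast\cP v\subseteq\cM_J\votimes\cM_{J^\perp}.
\]

\vspace{0.2cm}

So the only source of large normalizers is commutation in the Coxeter diagram. This settles the existence of Cartan subalgebras. Recall that $\cA\subseteq\cM$ is regular if $\Nor_\cM(\cA)=\cM$, and Cartan if it is moreover maximal abelian.

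\vspace{0.3cm}

\noindent {\bf Theorem B.} Let $(W,S)$ and $q$ be arbitrary.
\begin{enumerate}
\item $\cM_q$ has a Cartan subalgebra if and only if $W$ is amenable.
\item Suppose that $(W,S)$ is irreducible. Then a non-injective corner of $\cM_q$ has no diffuse injective regular subalgebra, and it is not a tensor product of two diffuse von Neumann algebras.
\end{enumerate}

\vspace{0.2cm}

As $\cM_q$ may have atoms, we include corners in the definition of strong solidity. We call $\cM$ {\it strongly solid} if $\Nor_{p\cM p}(\cA)$ is injective for every projection $p$ and every diffuse injective $\cA\subseteq p\cM p$.

\vspace{0.3cm}

\noindent {\bf Theorem C.} For arbitrary $(W,S)$ and $q$ the following are equivalent.
\begin{enumerate}
\item $\cM_q$ is strongly solid.
\item There is no $J\subseteq S$ with $W_J$ infinite and $W_{J^\perp}$ non-amenable.
\item $W$ does not contain $\mathbb{Z}\times\mathbb{F}_2$.
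\end{enumerate}

\vspace{0.2cm}

We also obtain a result on locally compact groups. It applies in particular to the geometric completions of Kac--Moody groups over finite fields with irreducible non-amenable Weyl group.

\vspace{0.3cm}

\noindent {\bf Corollary D.} Let $G$ be a closed Weyl-transitive group of type preserving automorphisms of a locally finite building of irreducible, non-spherical, non-affine type. Then the group von Neumann algebra $\cL(G)$ has no Cartan subalgebra.

\vspace{0.3cm}

To prove Theorem A we consider the $\cA$-central states on the nuclear C$^\ast$-algebra $C(\Omega)\rtimes W$, where $\Omega$ is the combinatorial compactification of $W$. It is enough to find one that is invariant under the normalizer. This strategy goes back to Adams \cite{Adams} for equivalence relations; central states on boundary algebras were used by Boutonnet and Carderi \cite{BoutonnetCarderi}. The new step is Proposition \ref{Prop=Separable}: if $\cA$ does not intertwine into a proper $\cM_J$, then these states form a {\it norm separable} set. A fixed point then exists by a Baire category argument as in the Namioka--Asplund proof of the Ryll-Nardzewski theorem \cite{NamiokaAsplund}. The estimate behind separability, Proposition \ref{Prop=Bilinear}, is inspired by the free Cotlar identity of Mei and Ricard \cite{MeiRicard}. We do not need $L^p$-bounds for truncations, because we only ever multiply two truncations that point in different directions.

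\vspace{0.3cm}

\noindent {\it Structure.} Section \ref{Sect=Prelim} contains preliminaries. In Section \ref{Sect=Essential} we study the boundary of $W$ and deduce non-injectivity. Section \ref{Sect=Estimate} proves the estimate for truncated operators and Section \ref{Sect=States} constructs the invariant state. Theorems A and C are proved in Section \ref{Sect=Normalizers}, and Theorem B and Corollary D in Section \ref{Sect=Cartan}.

\vspace{0.3cm}

\noindent {\it Convention.} The set $S$ is always finite, and `almost all' means all but finitely many.

\section{Notation and preliminaries}\label{Sect=Prelim}

We refer to \cite{AB}, \cite{Davis} for Coxeter groups and to \cite{BrownOzawa} for operator algebras.

\subsection{Coxeter groups and walls}
Let $R$ be the set of reflections of $W$, which we also call {\it walls}. For $w\in W$ put $N(w)=\{r\in R\mid |rw|<|w|\}$. Let $\Omega$ be the closure of $W$ in $\{0,1\}^R$ under the embedding $w\mapsto N(w)$; this is the combinatorial compactification of \cite{CL}, \cite{Klisse}. We write $N(x)\subseteq R$ for the set given by $x\in\Omega$, and $N(Y)=\bigcup_{y\in Y}N(y)$ for $Y\subseteq\Omega$. The points of $W$ are isolated. Left translation extends to $\Omega$ by $N(wx)=N(w)\triangle wN(x)w^{-1}$.

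The {\it half-spaces} of a wall $r$ are the clopen set $H_r=\{x\mid r\in N(x)\}$ and its complement $H_r^c$. They are exchanged by $r$. A wall {\it separates} $x$ and $y$ if it lies in $N(x)\triangle N(y)$, and it {\it cuts} a set if it separates two of its points. We write $x\sim y$ if only finitely many walls separate $x$ and $y$, and $[x]$ for the class of $x$. An element $a\in W$ is a {\it prefix} of $x$ if $N(a)\subseteq N(x)$.

Two distinct walls {\it cross} if all four intersections of their half-spaces are non-empty, or equivalently if they generate a finite group. A family of walls is {\it nested} if suitable half-spaces for them are totally ordered by inclusion. A wall that crosses two members of a nested family crosses those in between. We write $r<r'$ if $H_{r'}\subsetneq H_r$. Only finitely many walls lie below a given one, and two walls in $N(x)$ either cross or are comparable.

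Let $\Pc(X)$ be the smallest parabolic subgroup containing $X\subseteq W$. Chains of parabolic subgroups have length at most $|S|$. We use the following known results.

\begin{enumerate}[(W1)]
\item The size of a family of pairwise crossing walls is bounded \cite{NibloReeves}. So by Dilworth's theorem the walls separating two points of $\Omega$ form a finite union of nested families.
\item For every $n$, almost all walls lie above a chain of $n$ walls. This is the parallel wall theorem \cite[Theorem 2.8]{BrinkHowlett} in the form \cite[Theorem 2.1]{MT}.
\item If $r<r'<r''$ then $r'\in\Pc(r,r'')$ \cite[Lemma 17]{Caprace}.
\item There is a constant $n_0$ with the following property \cite[Lemma 2.8]{CM}. Let $\alpha_0,\ldots,\alpha_k$ and $\beta_0,\ldots,\beta_l$ be nested families, listed in order, with $k,l>2n_0$ and such that every $\alpha_i$ crosses every $\beta_j$. Then either the two families have the same parabolic closure and it is of affine type, or $\Pc(\alpha_{n_0},\ldots,\alpha_{k-n_0})$ commutes with $\Pc(\beta_0,\ldots,\beta_l)$.
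\item Suppose that $W_J$ has no finite irreducible component. If $w$ has minimal length in $W_Jw$ and $w^{-1}Jw\subseteq S$, then $w\in W_{J^\perp}$ \cite[Proposition 5.5]{Deodhar}.
\end{enumerate}

\begin{lem}\label{Lem=Elementary}
Let $x,y\in\Omega$ and put $n(x,y)=|N(x)\cap N(y)|$.
\begin{enumerate}
\item If $x\notin W$ then $x$ is the limit of the initial segments of an infinite reduced word.
\item If $s\in S\cap N(x)\cap N(y)$ and $n(x,y)<\infty$, then $n(sx,y)<n(x,y)$.
\item If $x\sim y$ and $r$ separates $x$ and $y$, then $ry\sim x$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Two prefixes of $x$ are prefixes of every $w\in W$ near $x$. So their join in the weak order exists and is a prefix of $x$. It therefore suffices to show that every $r\in N(x)$ lies in $N(a)$ for a prefix $a$ of $x$. We use induction on $|r|$, the case $r\in S$ being clear. Choose $s\in S$ with $|srs|<|r|$. Then $srs\in N(b)$ for a prefix $b$ of $sx$. If $s\in N(sx)$ we replace $b$ by its join with $s$. Now $a=sb$ is as required.

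(2) For $g,h\in W$ we have $2n(g,h)=|g|+|h|-|g^{-1}h|$. If $s\in N(g)\cap N(h)$ then $|sg|<|g|$ and $|g^{-1}sh|>|g^{-1}h|$, so that $n(sg,h)<n(g,h)$. Let $g$ and $h$ run through the prefixes of $x$ and $y$.

(3) We claim that if $\beta$ separates $x$ and $ry$, then $\beta$ or $r\beta r$ separates $x$ and $y$. Otherwise $x,y$ lie on one side of $\beta$ and $rx,ry$ on the other. This is an open condition, so we may take $x,y\in W$ and represent them by points of the Tits cone. View the roots $\alpha_\beta,\alpha_r$ as linear forms. Then $\alpha_\beta-\alpha_\beta\circ r$ is a multiple of $\alpha_r$ and has the same non-zero sign at $x$ and $y$. So $r$ does not separate $x$ and $y$, a contradiction.
\end{proof}

\subsection{Hecke von Neumann algebras}
Let $\lambda$ be the left regular representation of $W$ and let $C(\Omega)$ act on $\ell^2(W)$ by multiplication. Together they generate a C$^\ast$-algebra $\fA$. The action $W\curvearrowright\Omega$ is amenable \cite{Lecureux}, \cite{Klisse}, so $\fA$ is nuclear and equals the universal crossed product $C(\Omega)\rtimes W$. In any representation of $\fA$ we write $P_Y$ for the spectral projection of a Borel set $Y\subseteq\Omega$, and $P_r=P_{H_r}$.

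The Hecke algebra acts on $\ell^2(W)$ by
\begin{equation}\label{Eqn=Ts}
T_s=\lambda_s+p_sP_s,\qquad s\in S.
\end{equation}
It generates an exact C$^\ast$-algebra $\bA_q\subseteq\fA$, and $\cM_q=\bA_q''$. For a reduced word $g=s_1\ldots s_n$ put $T_g=T_{s_1}\ldots T_{s_n}$. Then $T_g\delta_e=\delta_g$, $T_g^\ast=T_{g^{-1}}$, and $\delta_e$ defines a faithful trace $\tau$. The walls $r_i=s_1\ldots s_{i-1}s_is_{i-1}\ldots s_1$ enumerate $N(g)$, and \eqref{Eqn=Ts} gives
\begin{equation}\label{Eqn=Expansion}
\lambda_gT_g^\ast=(1+p_{s_n}\lambda_{r_n}P_{r_n})\ldots(1+p_{s_1}\lambda_{r_1}P_{r_1}).
\end{equation}
In particular,
\begin{equation}\label{Eqn=Creation}
T_g^\ast P_Y=\lambda_g^{-1}P_Y\qquad\textrm{if }N(g)\cap N(Y)=\emptyset.
\end{equation}

The algebra $\cM_J$ is the Hecke von Neumann algebra of $(W_J,J)$, and $\cM_{J\cup J^\perp}=\cM_J\votimes\cM_{J^\perp}$. The group $W_J$ is amenable precisely when its components are spherical or affine. In that case its Hecke algebra is a finite module over its center, so that $\cM_J$ is of type I.

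Let $\cE_J$ be the trace preserving conditional expectation onto $\cM_J$. The $T_w$ with $w$ minimal in $wW_J$ form an orthonormal basis of $\ell^2(W)$ as a right $\cM_J$-module. Now let $w$ be minimal in $W_JwW_K$ and put $I=J\cap wKw^{-1}$. Every element of this double coset is uniquely a reduced product $vwv'$ with $v\in W_J$ minimal in $vW_I$ and $v'\in W_K$. Also $T_sT_w=T_wT_{w^{-1}sw}$ for $s\in I$. It follows that
\begin{equation}\label{Eqn=DoubleCoset}
\cE_K(T_w^\ast xT_w)=\alpha_w(\cE_I(x)),\qquad x\in\cM_J,
\end{equation}
where $\alpha_w:\cM_I\rightarrow\cM_K$ is the trace preserving embedding $T_s\mapsto T_{w^{-1}sw}$.

\subsection{Intertwining}\label{Sect=Intertwining}
Let $\cM$ be a tracial von Neumann algebra with separable predual, and let $\cA\subseteq p\cM p$ and $\cB\subseteq\cM$ be von Neumann subalgebras. By \cite{Popa} the following are equivalent, and we then write $\cA\prec\cB$.
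\begin{itemize}
\item $pL^2(\cM)$ contains a non-zero $\cA$-$\cB$-bimodule of finite dimension over $\cB$.
\item There are no unitaries $u_n\in\cA$ with $\Vert\cE_\cB(xu_ny)\Vert_2\rightarrow0$ for all $x,y\in\cM$.
\item There are projections $a\in\cA$, $f\in\cB$, a unital normal $\ast$-homomorphism $\vartheta:a\cA a\rightarrow f\cB f$ and a non-zero partial isometry $v\in a\cM f$ with $xv=v\vartheta(x)$ for $x\in a\cA a$.
\end{itemize}
If $\cA\not\prec\cB_i$ for finitely many $\cB_i$, then one sequence $u_n$ works for all of them, and some abelian subalgebra of $\cA$ intertwines into none of them \cite[Corollary F.14]{BrownOzawa}. There is a central projection $z$ of $\Nor_{p\cM p}(\cA)$ such that $\cA(p-z)\not\prec\cB$, while $\cA p'\prec\cB$ for every non-zero projection $p'\leq z$ in $\cA'\cap p\cM p$ \cite[Lemma 2.4]{DHI}.

\section{Essential boundary points and non-injectivity}\label{Sect=Essential}

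In Sections \ref{Sect=Essential}, \ref{Sect=Estimate} and \ref{Sect=States} we assume that $(W,S)$ is irreducible and that $W$ is non-amenable. Note that $W$ is then its own only non-trivial normal parabolic subgroup.

\subsection{Essential points}

\begin{dfn}
A point of $\Omega$ is {\it essential} if it lies in none of the closures $w\overline{W_J}$ with $w\in W$ and $J\subsetneq S$. The essential points form a $W$-invariant Borel set $E\subseteq\Omega\backslash W$.
\end{dfn}

The limit $x$ of an infinite reduced word is essential if and only if every generator occurs infinitely often in the word. Indeed, this condition is clearly necessary. If it holds then every cofinite subset of $N(x)$ generates $W$, whereas $N(w\overline{W_J})\subseteq N(w)\cup wW_Jw^{-1}$.

For $U\subseteq U'\subseteq\Omega$ we write $U\Subset U'$ if $N(U)\cap N(\Omega\backslash U')$ is finite.

\begin{prop}\label{Prop=Essential}
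Let $x\in E$.
\begin{enumerate}
\item There are walls $\alpha_1<\alpha_2<\ldots$ in $N(x)$ with $H_{\alpha_{i+1}}\Subset H_{\alpha_i}$ and $\bigcap_iH_{\alpha_i}=[x]$.
\item The set $R_x$ of walls that cut $[x]$ is finite and equals $\{r\in R\mid rx\sim x\}$.
\end{enumerate}
In particular $[x]$ is finite, every neighborhood $U'$ of $[x]$ contains a half-space $H_r\Subset U'$ with $[x]\subseteq H_r$, and $n(x,y)<\infty$ whenever $y\not\sim x$.
\end{prop}
\begin{proof}
By (W1) a cofinite subset of $N(x)$ is a disjoint union of infinite chains $C_1,\ldots,C_k$. After removing finitely many walls, all tails of $C_i$ have the same parabolic closure $G_i$. The $G_i$ generate $W$. Call a finite segment of $C_i$ {\it long} if it has more than $2n_0+1$ members and still has parabolic closure $G_i$ when its first and last $n_0$ members are deleted. Every wall of $C_i$ is the start of a long segment.

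Let $i\neq j$. Suppose that some wall of $C_i$ lies below no wall of $C_j$. Then each later wall of $C_i$ crosses almost all walls of $C_j$. Applying (W4) to long segments shows that $G_i$ and $G_j$ are equal or commute. The same holds with $i$ and $j$ exchanged. In the remaining case almost every wall of either chain lies between two walls of the other, so that $G_i=G_j$ by (W3). Hence $G_1$ is normal in $W$, and so $G_1=W$.

Choose $\alpha_1<\alpha_2<\ldots$ in $C_1$ such that each segment from $\alpha_i$ to $\alpha_{i+1}$ is long. Since $W$ is not affine and has no central reflection, (W4) gives:
\begin{equation}\label{Eqn=NoGrid}
\textrm{a nested family of walls crossing $\alpha_i$ and $\alpha_{i+1}$ has at most $2n_0+1$ members.}
\end{equation}
Fix $w\in W\cap H_{\alpha_{i+1}}$. Let $r\in N(H_{\alpha_{i+1}})\cap N(H_{\alpha_i}^c)$ and let $\beta<r$ with $\beta\notin N(w)$. Then $H_\beta\supseteq H_r$ meets both $H_{\alpha_{i+1}}$ and $H_{\alpha_i}^c$. So does $H_\beta^c$, as it contains $w$ and $e$. Thus $\beta$ crosses $\alpha_i$ and $\alpha_{i+1}$. By \eqref{Eqn=NoGrid} a chain below $r$ has at most $|w|+2n_0+1$ members. By (W2) there are only finitely many such $r$, that is $H_{\alpha_{i+1}}\Subset H_{\alpha_i}$.

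Clearly $Z=\bigcap_iH_{\alpha_i}$ contains $[x]$. A wall that cuts $Z$ and does not cross $\alpha_i$ lies above $\alpha_i$. So it crosses almost all $\alpha_i$. By \eqref{Eqn=NoGrid} nested families of walls that cut $Z$ are finite, and then $Z=[x]$ by (W1). This proves (1).

By Lemma \ref{Lem=Elementary} (3) a wall $r$ cuts $[x]$ if and only if $r[x]=[x]$. Two walls of $R_x$ that do not cross would generate an infinite dihedral group stabilizing $[x]$. Its reflections would be an infinite nested family of walls cutting $Z$. So the walls of $R_x$ cross pairwise and (2) follows from (W1).
\end{proof}

\begin{dfn}
A set $Y\subseteq W$ is {\it remote} from $V\subseteq\Omega$ if for every $k\in W$ we have $N(gk)\cap N(V)=\emptyset$ for almost all $g\in Y$.
\end{dfn}

Remoteness passes to subsets of $Y$ and $V$, and to right translates of $Y$.

\begin{lem}\label{Lem=Remote}
\begin{enumerate}
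\item Let $Y$ be remote from a clopen set $V$ and let $f\in C(\Omega)$ be locally constant. Then for almost all $g\in Y$,
\[
T_g^\ast P_V=\lambda_g^{-1}P_V\qquad\textrm{and}\qquad fT_g^\ast P_V=f(g^{-1})T_g^\ast P_V.
\]
\item Let $x\in E$ and let $Y\subseteq\Omega$ be closed and disjoint from $[x]$. Then $x$ has a clopen neighborhood $V$, whose points have a common prefix $a$, such that $a^{-1}(Y\cap W)$ is remote from $a^{-1}V$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The first equality is \eqref{Eqn=Creation}. Fix $r\in R$. The wall $grg^{-1}$ separates $g$ and $gr$, so it lies in $N(g)\cup N(gr)$. For almost all $g\in Y$ it is therefore not in $N(V)$. This means that $r$ separates $g^{-1}$ from no point of $g^{-1}V$. As $f$ depends on finitely many walls, the second equality follows.

(2) Choose clopen sets $[x]\subseteq U_0\Subset U_1\Subset\Omega\backslash Y$ and put $F=N(U_0)\cap N(U_1^c)$. Let $a$ be a prefix of $x$ with $N(x)\cap F\subseteq N(a)$, and put
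\[
V=\{z\in U_0\mid N(z)\cap F\subseteq N(a)\subseteq N(z)\}.
\]
A wall that separates $a$ from $z\in V$ lies in $N(U_0)\backslash(F\cup N(a))$. So it does not separate $a$ from any $h\in U_1^c$, and thus $N(a^{-1}h)\cap N(a^{-1}V)=\emptyset$. Finally $n(g,gk)\geq|g|-|k|$ and $N(Y)\cap N(U_1)$ is finite. So for fixed $k$ we have $gk\in U_1^c$ for almost all $g\in Y\cap W$.
\end{proof}

\subsection{Non-injectivity}
Nuclearity and injectivity of Hecke operator algebras were studied in \cite{CKL}. For completeness we derive non-injectivity from Proposition \ref{Prop=Essential}. This subsection is not used for Theorem A.

\begin{lem}\label{Lem=PingPong}
There are a half-space $H\not\ni e$ and $t_1,t_2\in W\cap H$ with the following properties. The sets $t_1H,t_2H$ are disjoint and lie in $H$, the sets $t_1^{-1}H^c,t_2^{-1}H^c$ are disjoint and lie in $H^c$, and no wall crosses both the wall of $H$ and the wall of $t_iH$.
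\end{lem}
\begin{proof}
The powers of a Coxeter element $c$ are reduced \cite{Speyer}. So $x=\lim c^n$ and $y=\lim c^{-n}$ are essential points fixed by $c$. Every wall has an infinite $W$-orbit, since otherwise its conjugates generate a finite normal subgroup, whose parabolic closure is finite and normal. The classes $[x],[y]$ have infinite orbits since the action on $\Omega$ is amenable and $W$ is not. By Neumann's lemma some translate $z$ of $x$ satisfies $z\not\sim x$, $z\not\sim y$ and $R_z\cap R_x=\emptyset$.

Take $\alpha_1<\alpha_2<\ldots$ for $x$ as in Proposition \ref{Prop=Essential}. For fixed $j$ and large $k$ the walls $c^{-k}\alpha_jc^k$ are distinct elements of $N(y)$, and $e\in c^{-k}H_{\alpha_j}$. As $N([z])\cap N(y)$ is finite, we get $c^k[z]\subseteq H_{\alpha_j}$ for large $k$. Since $c^k[z]\neq[x]$, each $H_{\alpha_j}$ contains infinitely many distinct classes $c^k[z]$. No wall of $R_x$ cuts them, because $R_x$ is invariant under $c$.

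Finitely many walls cross both $\alpha_1$ and $\alpha_2$, and by compactness a wall that crosses all $\alpha_j$ lies in $R_x$. So we may fix $j$ such that every wall crossing $\alpha_1$ and $\alpha_j$ lies in $R_x$, and such that the group element $\alpha_1$ is not in $H_{\alpha_j}$. Two of the classes above have disjoint neighborhoods $H_{r_1},H_{r_2}\subseteq H_{\alpha_j}$ that are cut by no wall of $R_x$. Then no wall crosses both $\alpha_1$ and $r_i$. Put $H=H_{\alpha_1}$ and $t_i=r_i\alpha_1$. We have $t_i\in H_{r_i}$, $t_iH\subseteq H_{r_i}$ and $t_i^{-1}H^c\subseteq\alpha_1H_{r_i}$, which gives the lemma.
\end{proof}

\begin{thm}\label{Thm=NonInjective}
$\cM_q$ is non-injective.
\end{thm}
\begin{proof}
Let $g=t_{i_1}\ldots t_{i_n}$ and $g_j=t_{i_1}\ldots t_{i_j}$, with $g_{-1}=g_0=e$ and $g_{n+1}=g$. The walls $\gamma_j$ of $g_jH$ form a chain $\gamma_0<\ldots<\gamma_{n-1}$ in $N(g)$. Each $\beta\in N(g)$ crosses at most one of them. So we can assign to $\beta$ a {\it level} $j$ such that $\gamma_i<\beta$ for $i<j$ and $\beta<\gamma_i$ for $i>j$. A wall of level $j$ separates $g_{j-1}$ from $g_{j+2}$, and the levels of crossing walls differ by at most one. Hence each wall of $N(g)$ crosses at most $L=9\max_i|t_i|$ others.

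Expand the product \eqref{Eqn=Expansion} for a reduced word of $g$. Its terms are multiples of $\lambda_{\beta_m}P_{\beta_m}\ldots\lambda_{\beta_1}P_{\beta_1}$, where $\beta_1,\ldots,\beta_m$ is a subsequence of the enumeration of $N(g)$. Suppose that such a term does not vanish on $\delta_z$, and put $z_i=\beta_i\ldots\beta_1z$. Let $X_i$ be the set of walls of $N(g)\cap N(z_i)$ that come after $\beta_i$. These do not lie below $\beta_i$, and they do not lie above $\beta_i$ because $z_i\notin H_{\beta_i}$. So they cross $\beta_i$, and $|X_i|\leq L$. For $i<m$ we have $\beta_{i+1}\in X_i$. Lemma \ref{Lem=Elementary} (2), translated to the initial segment of the word that precedes $\beta_{i+1}$, gives $|X_{i+1}|<|X_i|$. So $m\leq L+1$ and consecutive $\beta_i$ cross. Counting terms we find $\Vert T_g\Vert\leq\kappa n$, with $\kappa$ independent of $g$.

Now let $n=2k+L+1$. If $z\notin g_kH$ then $\beta_1$ has level at most $k$ and $\beta_m$ has level at most $k+L$. So $z_m\notin g_{k+L+1}H$, which also holds if $m=0$. Therefore
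\[
T_g^\ast=T_g^\ast P_Y+P_{Y'}T_g^\ast(1-P_Y),\qquad Y=t_{i_1}\ldots t_{i_k}H,\quad Y'=t_{i_n}^{-1}\ldots t_{i_{n-k+1}}^{-1}H^c.
\]
If $\cM_q$ is injective then $\tau$ extends to an $\cM_q$-central state $\psi$ on $\cB(\ell^2(W))$. The $2^k$ possible sets $Y$ are disjoint, and so are the sets $Y'$. So we may choose $g$ with $\psi(P_Y),\psi(P_{Y'})\leq2^{-k}$. Then
\[
1=\psi(T_gT_g^\ast)=\psi(T_gT_g^\ast P_Y)+\psi(P_{Y'}T_g^\ast(1-P_Y)T_g)\leq2(\kappa n)^22^{-k/2},
\]
which is false for large $k$.
\end{proof}

\section{An estimate for truncated operators}\label{Sect=Estimate}

In order to treat reducible systems later on we allow coefficients. Let $\cN$ be a tracial von Neumann algebra with separable predual and let $\bN\subseteq\cN$ be a separable, unital, $\sigma$-weakly dense C$^\ast$-subalgebra. Put
\[
\cM=\cN\votimes\cM_q,\qquad\bC=\bN\minotimes\bA_q,\qquad\bB=\bN\minotimes\fA.
\]
These act on $L^2(\cM)=L^2(\cN)\otimes\ell^2(W)$. We write $\widehat{c}$ for the vector given by $c\in\cM$, and we omit tensor signs and representation symbols. Let $\bC_0$ be the $\ast$-algebra of finite sums $c=\sum_gc_gT_g$ with $c_g\in\bN$. For $U\subseteq\Omega$ put $c_U=\sum_{g\in U\cap W}c_gT_g$.

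A vector $\zeta$ in a unital representation of $\bB$ is called {\it subtracial} if $\Vert c\zeta\Vert\leq\Vert c\Vert_2$ for all $c\in\bC$. For example $\widehat{c}$ is subtracial if $\Vert c\Vert\leq1$.

\begin{lem}\label{Lem=Coefficient}
Let $x\in E$ and let $Y\subseteq\Omega$ be closed and disjoint from $[x]$. For every sufficiently small clopen neighborhood $U$ of $x$ there are a finite set $F\subseteq W$ and a constant $\kappa$ such that
\[
\Big|\sum_m\la d_m\lambda_mP_U\zeta,P_U\zeta\ra\Big|\leq\kappa\Big(\sum_m\Vert d_m\Vert_2^2\Big)^{1/2}
\]
for all subtracial $\zeta$ and all finite families $d_m\in\bN$ indexed by elements $m\in W\backslash F$ with $m\in Y$ or $m^{-1}\in Y$.
\end{lem}
\begin{proof}
Splitting the sum and taking adjoints, we may assume that $m^{-1}\in Y$ for all $m$. Take $a$ and $V$ from Lemma \ref{Lem=Remote} (2) and let $U\subseteq V$. Put $U'=a^{-1}U$ and $m'=a^{-1}ma$. The elements $(m')^{-1}$ lie in a set that is remote from $U'$. So by Lemma \ref{Lem=Remote} (1), for $m$ outside a finite set $F$,
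\[
P_{U'}\lambda_{m'}P_{U'}=1_{U'}(m')T_{m'}P_{U'}.
\]
As $a$ is a prefix of all points of $U$, we have $N(a^{-1})\cap N(U')=\emptyset$. So \eqref{Eqn=Creation} gives $\lambda_a^{-1}P_U\zeta=P_{U'}T_a^\ast\zeta$. With $d=\sum_m1_{U'}(m')d_mT_{m'}$ the sum in the statement therefore equals
\[
\la dP_{U'}T_a^\ast\zeta,T_a^\ast\zeta\ra=\la\lambda_a^{-1}P_U\zeta,d^\ast T_a^\ast\zeta\ra.
\]
Its modulus is at most $\Vert T_a\Vert\Vert d\Vert_2$.
\end{proof}

In the next proposition there is no control of $\Vert c_U\Vert$, and $P_V\zeta$ need not be subtracial. The estimate holds because $U$ and $V$ point in different directions.

\begin{prop}\label{Prop=Bilinear}
Let $x,y\in E$ with $n(x,y)=0$. For all sufficiently small clopen neighborhoods $U$ of $x$ and $V$ of $y$ there is a constant $\kappa$ such that
\begin{equation}\label{Eqn=Bilinear}
\Vert c_U^\ast P_V\zeta\Vert\leq\kappa\Vert c\Vert\qquad\textrm{for all $c\in\bC_0$ and all subtracial $\zeta$.}
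\end{equation}
\end{prop}
\begin{proof}
Fix disjoint clopen sets $U^+\supseteq[x]$ and $V^+\supseteq[y]$. Let $U\Subset U^+$ and $V\Subset V^+$ be so small that Lemma \ref{Lem=Coefficient} holds for $U$ with $Y=V^+$ and for $V$ with $Y=U^+$. The set $N(U)\cap N(V)$ is finite, so it is empty if $U$ and $V$ are small enough.

Let $\Sigma$ be the set of $m\in W$ with $mU\cap U\neq\emptyset$ and $mV\cap V\neq\emptyset$. We claim that for almost all $m\in\Sigma$ one of $m,m^{-1}$ lies in $U^+$ and the other in $V^+$. Take $g\in U$ and $h\in V$ with $mg\in U$ and $mh\in V$. No wall separates $e$ from both $g$ and $h$, so no wall separates $m$ from both $mg$ and $mh$. Hence $N(m)\subseteq N(mg)\cup N(mh)$. By symmetry assume that $n(m,mg)\geq|m|/2$. A wall in $N(m)\cap N(mg)$ is not in $N(mh)$, so it separates $m$ from both $e$ and $mh$. Translating by $m^{-1}$ gives $n(m^{-1},h)\geq|m|/2$. For large $|m|$ these two inequalities force $m\in U^+$ and $m^{-1}\in V^+$. This proves the claim. So both instances of Lemma \ref{Lem=Coefficient} apply on a cofinite subset $\Sigma'\subseteq\Sigma$, say with constant $\kappa_0$.

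Let $\Vert c\Vert\leq1$. By \eqref{Eqn=Creation} we have $c_U^\ast P_V=\sum_{g\in U}c_g^\ast\lambda_g^{-1}P_V$, and so
\[
\Vert c_U^\ast P_V\zeta\Vert^2=\sum_{m\in\Sigma}\la d_m\lambda_mP_V\zeta,P_V\zeta\ra,\qquad d_m=\sum_{g\in U,\:mg\in U}c_{mg}c_g^\ast.
\]
Since $\sum_gc_gc_g^\ast=({\rm id}\otimes\tau)(cc^\ast)\leq1$, we have $\Vert d_m\Vert\leq1$. Lemma \ref{Lem=Coefficient} for $U$ and the vector $\widehat{c}$ gives
\[
\sum_{m\in\Sigma'}\Vert d_m\Vert_2^2=\sum_{m\in\Sigma'}\la d_m\lambda_mP_U\widehat{c},P_U\widehat{c}\ra\leq\kappa_0\Big(\sum_{m\in\Sigma'}\Vert d_m\Vert_2^2\Big)^{1/2}.
\]
So the left hand side is at most $\kappa_0^2$. Now Lemma \ref{Lem=Coefficient} for $V$ and $\zeta$ yields $\Vert c_U^\ast P_V\zeta\Vert^2\leq|\Sigma\backslash\Sigma'|+\kappa_0^2$.
\end{proof}

\section{Central states on the boundary algebra}\label{Sect=States}

We keep the notation of Section \ref{Sect=Estimate}. This section proves the following theorem, whose hypotheses are assumed throughout.

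\begin{thm}\label{Thm=Invariant}
Let $\cA\subseteq p\cM p$ be an injective von Neumann subalgebra such that $\cA\not\prec\cN\votimes\cM_J$ for all $J\subsetneq S$. Then there is a unital completely positive map $\theta:\fA\rightarrow\cB(L^2(\cM)p)$ that extends the left action of $\bA_q$ and whose range commutes with the left action of $\cN$ and the right action of $\Nor_{p\cM p}(\cA)$.
\end{thm}

\subsection{Central states}
For a subtracial vector $\xi\in\cH$ let $L_\xi:L^2(\cM)\rightarrow\cH$ be the contraction with $L_\xi\widehat{c}=c\xi$ for $c\in\bC$. It intertwines the actions of $\bC$. For $a\in\cM$ we write $a\xi=L_\xi\widehat{a}$. This vector is subtracial if $\Vert a\Vert\leq1$. Put $\theta_\xi(X)=L_\xi^\ast XL_\xi$.

Let $\psi$ be a positive functional on $\bB$ with $\psi|_\bC=\tau(p\,\cdot\,)$. Let $\cH_\psi$ be its GNS space, with cyclic vector $\xi_\psi$. Then $L_{\xi_\psi}$ is a partial isometry with initial space $L^2(\cM)p$. The group $\cU(p\cM p)$ acts on the set of such functionals by
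\[
(v\cdot\psi)(X)=\la Xv\xi_\psi,v\xi_\psi\ra,\qquad X\in\bB.
\]
If $c_k\in\bC$ are contractions with $\Vert c_k-v\Vert_2\rightarrow0$, then $\psi(c_k^\ast\cdot c_k)\rightarrow v\cdot\psi$ in norm, uniformly in $\psi$. So the action is by affine weak-$\ast$ continuous contractions, and hence by isometries.

Let $\cK$ be the set of those $\psi$ that are fixed by $\cU(\cA)$. It is convex, weak-$\ast$ compact and invariant under the normalizer of $\cA$. If $v\cdot\psi=\psi$ then $\la Xav\xi_\psi,bv\xi_\psi\ra=\la Xa\xi_\psi,b\xi_\psi\ra$ for $a,b\in\bC$. Therefore $\theta_{\xi_\psi}(X)$ commutes with right multiplication by $v$, for every $X$ in the von Neumann algebra generated by $\bB$ on $\cH_\psi$.

By \cite{Connes} $\cA$ is generated by an increasing sequence of unital finite dimensional subalgebras $\cA_n$. Fix a free ultrafilter $\omega$ and write $\mathbb{E}_u=\lim_{n\rightarrow\omega}\int_{\cU(\cA_n)}du$. Let $\varphi(X)=\mathbb{E}_u\la X\widehat{u},\widehat{u}\ra$ and $\eta=\xi_\varphi$. By continuity,
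\begin{equation}\label{Eqn=Eta}
\la\theta_\eta(X)\zeta_1,\zeta_2\ra=\mathbb{E}_u\la X(\zeta_1u),\zeta_2u\ra,\qquad X\in\bB,\quad\zeta_1,\zeta_2\in L^2(\cM).
\end{equation}
So $\varphi$ is fixed by each $\cU(\cA_n)$, and by density $\varphi\in\cK$.

\begin{lem}\label{Lem=Support}
For every $\psi\in\cK$ we have $P_E=1$ on $\cH_\psi$.
\end{lem}
\begin{proof}
Let $J\subsetneq S$ and $Y=\overline{W_J}$. Distinct cosets of $W_J$ have disjoint closures. Indeed, if $w\neq e$ is minimal in $W_JwW_J$, then the first letter of $w$ separates $W_J$ from $wW_J$. The positive operator $\theta_{\xi_\psi}(P_Y)$ is supported on $L^2(\cM)p$ and commutes with the left action of $\cN\votimes\cM_J$ and the right action of $\cA$. Let $w$ run through the minimal representatives of $W/W_J$. By \eqref{Eqn=Creation} we have $T_wP_Y=\lambda_wP_Y$. So the canonical trace of $\theta_{\xi_\psi}(P_Y)$ in the commutant of $\cN\votimes\cM_J$ is
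\[
\sum_w\Vert P_YT_w^\ast\xi_\psi\Vert^2=\sum_w\Vert P_{wY}\xi_\psi\Vert^2\leq1.
\]
Since $\cA\not\prec\cN\votimes\cM_J$ this operator is zero. Hence $P_{wY}\xi_\psi=0$ for all $w$ and $J$, that is $P_E\xi_\psi=\xi_\psi$. As $P_E$ commutes with $\bB$ the lemma follows.
\end{proof}

\subsection{Separability}
We define a countable family $\cF$ of representations of $\bB$ on separable Hilbert spaces. It has two kinds of members.

Fix a countable $\Vert\cdot\Vert_2$-dense subset $\mathcal{D}$ of the unit ball of $\cM$. For $a\in\mathcal{D}$ and $U\subseteq\Omega$ clopen, $\cF$ contains the GNS representation of
\[
\varphi_{a,U}(X)=\mathbb{E}_u\big\la X\big((P_U\widehat{au})^\ast\big),(P_U\widehat{au})^\ast\big\ra,
\]
where $\ast$ is the involution of $L^2(\cM)$.

Next let $F'\subseteq F\subseteq R$ be finite. Put $E_F=\{x\in E\mid R_x=F\}$ and $E_F^+=\{x\in E_F\mid N(x)\cap F=\emptyset\}$. These sets are Borel by Proposition \ref{Prop=Essential} (2), and each class meets $E_F^+$ at most once. Let $E_{F,F'}$ be the set of $x\in E_F$ with $N(x)\cap F=F'$ that are equivalent to a point $\sigma(x)\in E_F^+$. Thus $N(\sigma(x))=N(x)\backslash F$. Let $\Lambda_F$ be the group of $w\in W$ with $wH_r=H_r$ for all $r\in F$. It preserves $E_{F,F'}$ and $E_F^+$, and it commutes with $\sigma$. Letting $f\in C(\Omega)$ act as $f\circ\sigma$, we obtain a covariant representation of $(C(\Omega),\Lambda_F)$ on $P_{E_{F,F'}}\cH_\varphi$ that commutes with $\bN$. Inducing it to $W$ gives a representation $\pi_{F,F'}$ of $\bB$. We include these in $\cF$.

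\begin{prop}\label{Prop=Separable}
Every $\psi\in\cK$ is normal with respect to $\bigoplus_{\pi\in\cF}\pi$. In particular $\cK$ is norm separable.
\end{prop}
\begin{proof}
Let $z$ be the largest central projection of the von Neumann algebra generated by $\bB$ on $\cH_\psi$ such that $\cH=z\cH_\psi$ is disjoint from every member of $\cF$. We must show that $\xi=z\xi_\psi$ is zero. Note that $\xi$ is subtracial and that $\theta_\xi(\bB)$ commutes with the right action of $\cA$. The operator
\[
\Phi=L_\xi L_\eta^\ast:\cH_\varphi\rightarrow\cH
\]
intertwines $\bC$ and satisfies $\Phi\eta=\xi$. We show that $\Phi=0$.

\vspace{0.3cm}

\noindent {\bf Claim 1:} Let $U,V$ be clopen sets such that \eqref{Eqn=Bilinear} holds and $U\cap W$ is remote from $V$. Then $P_V\Phi P_U=0$.

\vspace{0.2cm}

\noindent {\it Proof of the claim.} By \eqref{Eqn=Ts} the finite sums $X=\sum_ib_if_i$, with $b_i\in\bC_0$ and $f_i$ locally constant, form a dense $\ast$-subalgebra $\bB_0\subseteq\bB$. Fix a self-adjoint $X$ of this form. For $c\in\bC_0$ put
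\[
d=\sum_i\sum_{g\in U}f_i(g^{-1})b_ic_g^\ast T_g^\ast\in\bC_0,\qquad\textrm{so that}\qquad\widehat{d}=X\big((P_U\widehat{c})^\ast\big).
\]
By Lemma \ref{Lem=Remote} (1) there is a finite set $F\subseteq U\cap W$, independent of $c$, with
\[
Xc_U^\ast P_V=dP_V+\sum_i\sum_{g\in F}b_ic_g^\ast(f_i-f_i(g^{-1}))T_g^\ast P_V.
\]
Let $\Vert c\Vert\leq1$ and let $\zeta\in\cH$ be subtracial. Write
\[
\la P_V\zeta,c_U\xi\ra=\la c_U^\ast P_V\zeta,\xi-X\xi\ra+\la Xc_U^\ast P_V\zeta,\xi\ra.
\]
We estimate the first term by \eqref{Eqn=Bilinear}. For the second we use $\Vert d^\ast\xi\Vert\leq\Vert d\Vert_2$ and $\Vert c_gb_i^\ast\xi\Vert\leq\Vert b_i\Vert\Vert c_g\Vert_2$. This gives
\begin{equation}\label{Eqn=Key}
|\la P_V\zeta,L_\xi P_U\widehat{c}\ra|\leq\kappa\Vert\xi-X\xi\Vert+\big\Vert X\big((P_U\widehat{c})^\ast\big)\big\Vert+\kappa_X\Vert P_F\widehat{c}\Vert.
\end{equation}
Here $\kappa_X$ does not depend on $c$ and $\zeta$, and $\kappa$ depends only on $U$ and $V$. Both sides are $\Vert\cdot\Vert_2$-continuous in $c$. So by Kaplansky's theorem \eqref{Eqn=Key} holds on the unit ball of $\cM$.

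Let $a,b\in\mathcal{D}$. We take $c=au$ and $\zeta=bu\xi$ and average over $u$. By right $\cA$-modularity of $\theta_\xi(P_V)$ and \eqref{Eqn=Eta},
\[
\mathbb{E}_u\la P_Vbu\xi,L_\xi P_U\widehat{au}\ra=\mathbb{E}_u\la(\theta_\xi(P_V)\widehat{b})u,P_U\widehat{au}\ra=\la\theta_\xi(P_V)\widehat{b},\theta_\eta(P_U)\widehat{a}\ra.
\]
Further $\mathbb{E}_u\Vert P_F\widehat{au}\Vert^2=\Vert P_Fa\eta\Vert^2=0$ by Lemma \ref{Lem=Support}. So
\[
|\la\theta_\xi(P_V)\widehat{b},\theta_\eta(P_U)\widehat{a}\ra|\leq\kappa\Vert\xi-X\xi\Vert+\varphi_{a,U}(X^2)^{1/2}.
\]
The representation $\cH$ is disjoint from the GNS representation of $\varphi_{a,U}$. So on their direct sum $1\oplus0$ is a strong limit of self-adjoint elements of $\bB_0$, and the right hand side can be made arbitrarily small. Thus $\theta_\xi(P_V)\theta_\eta(P_U)=0$. This says that $P_VL_\xi$ and $P_UL_\eta$ have orthogonal initial spaces, so $P_V\Phi P_U=0$.

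\vspace{0.3cm}

\noindent {\bf Claim 2:} Let $Y,Y'\subseteq E$ be Borel sets such that no point of $Y$ is equivalent to a point of $Y'$. Then $P_{Y'}\Phi P_Y=0$.

\vspace{0.2cm}

\noindent {\it Proof of the claim.} Let $\Delta$ be the set of $(x,y)\in E\times E$ such that $P_V\Phi P_U\neq0$ for all clopen neighborhoods $U$ of $x$ and $V$ of $y$. By inner regularity and compactness it suffices to show that $x\sim y$ for all $(x,y)\in\Delta$. As $\Phi$ intertwines $T_s$ we have
\begin{equation}\label{Eqn=Commutator}
\Phi\lambda_s-\lambda_s\Phi=p_s(P_s\Phi-\Phi P_s).
\end{equation}
So for small $U\ni x$ and $V\ni y$,
\[
P_V\Phi P_U=\lambda_sP_{sV}\Phi P_{sU}\lambda_s+p_s\big(1_{H_s}(y)-1_{H_s}(sx)\big)P_V\Phi P_{sU}\lambda_s.
\]
This gives two rules for $(x,y)\in\Delta$ and $s\in S$.
\begin{enumerate}[(a)]
\item If $s$ separates $x$ and $y$, then $(sx,sy)\in\Delta$. In this case $n(sx,sy)=n(x,y)$.
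\item If $s\in N(x)\cap N(y)$, then $(sx,sy)\in\Delta$ or $(sx,y)\in\Delta$. If $n(x,y)$ is finite, then $n$ is smaller for both pairs, by Lemma \ref{Lem=Elementary} (2).
\end{enumerate}
Suppose that $\Delta$ contains an inequivalent pair. By Proposition \ref{Prop=Essential} we may choose $(x,y)\in\Delta$ with $n(x,y)$ finite and minimal. If $n(x,y)>0$, apply (a) to the successive letters of an infinite reduced word for $x$ until the first wall of $N(y)$ is reached. Then (b) contradicts minimality. So $n(x,y)=0$.

Take a closed neighborhood $U$ of $x$ that is disjoint from $[y]$. Lemma \ref{Lem=Remote} (2) gives a neighborhood $V$ of $y$ and a prefix $a$ of $y$ such that $a^{-1}U\cap W$ is remote from $a^{-1}V$. Applying (a) to the letters of $a$ we get $(a^{-1}x,a^{-1}y)\in\Delta$ and $n(a^{-1}x,a^{-1}y)=0$. By Proposition \ref{Prop=Bilinear}, Claim 1 applies to small neighborhoods of these two points. This contradicts the definition of $\Delta$.

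\vspace{0.3cm}

\noindent {\it Remainder of the proof.} Suppose that $\Phi\neq0$. Let $Y$ be a Borel set with $P_Y\Phi=0$. Then $P_YT_s\Phi=P_Y\Phi T_s=0$ and $P_YP_s\Phi=0$. Hence $P_Y\lambda_s\Phi=0$, that is $P_{sY}\Phi=0$. Now the $W$-translates of the sets $E_F^+$ cover $E$: for $x\in E$ and $w\in W$ close to $x$, no wall of $R_x$ separates $w$ from $x$, so $w^{-1}x$ lies in one of them. Therefore $P_{E_F^+}\Phi\neq0$ for some $F$. By Claim 2 there is an $F'\subseteq F$ with
\[
\Phi_0=P_{E_F^+}\Phi P_{E_{F,F'}}\neq0,\qquad\textrm{and}\qquad f\Phi_0=\Phi_0(f\circ\sigma)\quad\textrm{for }f\in C(\Omega).
\]

If $s\in S\backslash F$, then $s$ cuts no class in $E_F$. So Claim 2 and \eqref{Eqn=Commutator} give $\Phi\lambda_sP_{E_F}=\lambda_s\Phi P_{E_F}$. This holds for every finite $F\subseteq R$, and $sE_F=E_{sFs}$. By induction on $|w|$ we obtain
\[
\Phi\lambda_wP_{E_F}=\lambda_w\Phi P_{E_F}\qquad\textrm{if }N(w^{-1})\cap F=\emptyset.
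\]
In particular $\Phi_0$ intertwines $\Lambda_F$. It also intertwines $\bN$.

Let $w$ run through representatives of $W/\Lambda_F$ and consider the map $(\zeta_w)_w\mapsto\sum_w\lambda_w\Phi_0\zeta_w$ on the space of $\pi_{F,F'}$. The term with index $w$ is supported on $wE_F$. If $x\in wE_F$ then $w$ maps the half-spaces of $F$ onto those of $R_x$, so $x$ lies in at most $2^{|F|}|F|!$ of these sets. Hence the map is bounded. It is a non-zero $\bB$-intertwiner from $\pi_{F,F'}$ to $\cH$, which contradicts the choice of $z$.

So $\xi=0$. It follows that $\cK$ lies in the predual of a von Neumann algebra on a separable Hilbert space, and this predual is norm separable.
\end{proof}

\subsection{A fixed point}

\begin{proof}[Proof of Theorem \ref{Thm=Invariant}]
Let $\mathcal{G}$ be the group of unitaries of $p\cM p$ that normalize $\cA$. Let $\cK_0\subseteq\cK$ be a minimal non-empty weak-$\ast$ closed $\mathcal{G}$-invariant set, and let $\epsilon>0$. By Proposition \ref{Prop=Separable}, $\cK_0$ is covered by countably many closed balls of radius $\epsilon$. These are weak-$\ast$ closed, so by Baire's theorem one of them has non-empty interior in $\cK_0$. By minimality and compactness finitely many translates of this interior cover $\cK_0$. As $\mathcal{G}$ acts by isometries, $\cK_0$ is totally bounded and hence norm compact.

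The isometry group of $\cK_0$ is then compact, so $\cK_0$ carries a $\mathcal{G}$-invariant probability measure. Its barycenter $\psi\in\cK$ is fixed by $\mathcal{G}$. The map $\theta_{\xi_\psi}$ is $\bC$-bimodular and its range commutes with the right action of $\mathcal{G}$. Its restriction to $\fA$ is the required map $\theta$.
\end{proof}

\section{Normalizers and strong solidity}\label{Sect=Normalizers}

From now on $(W,S)$ is again arbitrary.

\subsection{Parabolic subalgebras}
The next two lemmas adapt Popa's method of controlling normalizers \cite{Popa}, see also \cite{Vaes}.

\begin{lem}\label{Lem=Bimodule}
Let $J,K\subseteq S$ and suppose that $W_J$ has no finite irreducible component. Let $\cQ\subseteq f\cM_Jf$ be a von Neumann subalgebra such that, inside $\cM_J$, we have $\cQ\not\prec\cM_I$ for all $I\subsetneq J$. Let $\cH\subseteq f\ell^2(W)$ be a non-zero $\cQ$-$\cM_K$-bimodule of finite dimension over $\cM_K$. Then $J\subseteq K$ and $\cH\subseteq\ell^2(W_{J\cup J^\perp}W_K)$.
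\end{lem}
\begin{proof}
Take unitaries $u_n\in\cQ$ with $\Vert\cE_I(xu_ny)\Vert_2\rightarrow0$ for all $x,y\in\cM_J$ and $I\subsetneq J$. Let $w$ be minimal in $W_JwW_K$ and suppose that $J\cap wKw^{-1}\neq J$. By \eqref{Eqn=DoubleCoset} we have $\Vert\cE_K(x^\ast u_ny)\Vert_2\rightarrow0$ for all $x,y\in\cM_JT_w\cM_K$. Hence $u_nXu_n^\ast\rightarrow0$ weakly in $L^2(\la\cM_q,e_{\cM_K}\ra)$ for every square integrable $X$ supported on $\ell^2(W_JwW_K)$. So $f\ell^2(W_JwW_K)$ contains no non-zero $\cQ$-$\cM_K$-bimodule of finite dimension. The projection onto $\ell^2(W_JwW_K)$ is bimodular, so it vanishes on $\cH$.

For the remaining double cosets we have $w^{-1}Jw\subseteq K$. Then $w\in W_{J^\perp}$ by (W5), and so $J\subseteq K$.
\end{proof}

\begin{lem}\label{Lem=Control}
Let $\cA\subseteq\cP\subseteq p\cM_qp$ be von Neumann subalgebras such that $\cP$ contains $\cA'\cap p\cM_qp$ and is generated by unitaries that normalize $\cA$. Let $J\subseteq S$ be minimal with $\cA\prec\cM_J$.
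\begin{enumerate}
\item There is a non-zero partial isometry $v$ with $vv^\ast\in\cP$ and $v^\ast\cP v\subseteq\cM_{J\cup J^\perp}$.
\item If $\cA p'\prec\cM_K$ for all non-zero projections $p'\in\cA'\cap p\cM_qp$, then $J\subseteq K$.
\end{enumerate}
\end{lem}
\begin{proof}
A finite component of $W_J$ would give a finite dimensional tensor factor of $\cM_J$. So by minimality there is none. Take $\vartheta:a\cA a\rightarrow f\cM_Jf$ and $v$ as in Section \ref{Sect=Intertwining}. Cutting $a$ by a central projection of $\cA$, we may assume that $\cA a$ is finitely generated as a right $a\cA a$-module. We may also assume that $f$ is the support of $\cE_J(v^\ast v)$. By \cite[Remark 3.8]{Vaes} and minimality of $J$, the algebra $\cQ=\vartheta(a\cA a)$ then satisfies the hypothesis of Lemma \ref{Lem=Bimodule}. As $vv^\ast$ commutes with $a\cA a$, we have $vv^\ast=ap'\in\cP$ for a projection $p'\in\cA'\cap p\cM_qp$ below the central support of $a$.

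(1) If $u$ normalizes $\cA$, then the closed span of $v^\ast u\cA v\cM_J$ is a $\cQ$-$\cM_J$-bimodule that is finitely generated over $\cM_J$. By Lemma \ref{Lem=Bimodule} we get $v^\ast uv\in\cM_{J\cup J^\perp}$.

(2) There is a non-zero $\cA$-$\cM_K$-bimodule $\cH\subseteq p'\ell^2(W)$ of finite dimension. Then $a\cH\neq0$, and Lemma \ref{Lem=Bimodule} applies to $v^\ast\cH$.
\end{proof}

\subsection{Normalizers of injective subalgebras}

\begin{proof}[Proof of Theorem A]
We cut $\cA$ and $\cP$ by a central projection of $\cP$; this preserves the hypotheses of Lemma \ref{Lem=Control}. By Section \ref{Sect=Intertwining} we may thus assume that $\cP$ has no injective direct summand, and that $\cA\prec\cM_K$ implies $\cA p'\prec\cM_K$ for all non-zero projections $p'\in\cA'\cap p\cM_qp$. Take $J$ and $v$ from Lemma \ref{Lem=Control}. Then
\begin{equation}\label{Eqn=Smallest}
\cA\prec\cM_K\quad\textrm{implies}\quad J\subseteq K.
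\end{equation}
It remains to show that $W_{J^\perp}$ is non-amenable. Suppose that it is amenable.

Choose partial isometries $w_1,\ldots,w_k\in\cP$ with $w_i^\ast w_i\leq vv^\ast$ such that $z=\sum_iw_iw_i^\ast$ is a non-zero central projection of $\cP$. Conjugation by the row $(w_1v,\ldots,w_kv)$ identifies $\cA z\subseteq\cP z$ with subalgebras $\widetilde{\cA}\subseteq\widetilde{\cP}\subseteq\widetilde{p}\cM\widetilde{p}$, where
\[
\cM=M_k(\mathbb{C})\otimes\cM_{J\cup J^\perp}=\cN\votimes\cM_{J_1}\votimes\ldots\votimes\cM_{J_l}.
\]
Here $J_1,\ldots,J_l$ are the non-amenable components of $J$ and $\cN$ is injective. Let $\bN\subseteq\cN$ be a $\sigma$-weakly dense unital AF-algebra, and let $\bA_i\subseteq\fA_i$ be the algebras $\bA_q\subseteq\fA$ of the system $J_i$. Let $\bD_i$ be the C$^\ast$-algebra on $L^2(\cM)\widetilde{p}$ generated by the left actions of $\bN,\bA_1,\ldots,\bA_i$ and the right action of $\widetilde{\cP}$.

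By \eqref{Eqn=Smallest}, Theorem \ref{Thm=Invariant} applies to $\widetilde{\cA}$ and $J_i$, with the other tensor factors as coefficients. So the action of $\bA_i$ extends to a unital completely positive map from $\fA_i$ into the commutant of $\bD_{i-1}$. As $\fA_i$ is nuclear, multiplication $\bA_i\minotimes\bD_{i-1}\rightarrow\bD_i$ is bounded. Also $\bD_0$ is a quotient of $\bN\minotimes\widetilde{\cP}^{\rm op}$. So the left and right actions define a representation of
\[
\bC\minotimes\widetilde{\cP}^{\rm op},\qquad\textrm{where}\qquad\bC=\bN\minotimes\bA_1\minotimes\ldots\minotimes\bA_l.
\]
Since $\bC$ is exact, the canonical map $\bC^{\ast\ast}\minotimes\widetilde{\cP}^{\rm op}\rightarrow(\bC\minotimes\widetilde{\cP}^{\rm op})^{\ast\ast}$ is bounded \cite[Sections 9.2 and 9.3]{BrownOzawa}. As $\cM$ is a direct summand of $\bC^{\ast\ast}$, the left and right actions define a representation of $\cM\minotimes\widetilde{\cP}^{\rm op}$. Restricting it to $\widetilde{\cP}\minotimes\widetilde{\cP}^{\rm op}$ acting on $L^2(\widetilde{\cP})$ shows that $\widetilde{\cP}\simeq\cP z$ is semidiscrete, hence injective. This is a contradiction.
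\end{proof}

\subsection{Strong solidity}

\begin{proof}[Proof of Theorem C]
If a diffuse algebra intertwines into $\cM_J$ then $W_J$ is infinite. So (2) implies (1) by Theorem A.

Suppose that $W_J$ is infinite and $W_{J^\perp}$ is non-amenable. We may take $J$ irreducible. Then $\cM_J$ has a non-zero diffuse direct summand $\cM_Jz$. If $W_J$ is non-amenable this follows from Theorem \ref{Thm=NonInjective}. If $W_J$ is affine it holds because the Plancherel measure of an affine Hecke algebra has a non-zero continuous part \cite{Opdam}. Let $\cA\subseteq\cM_Jz$ be diffuse and abelian. Then $\Nor_{z\cM_qz}(\cA)$ contains $z\otimes\cM_{J^\perp}$, which is non-injective by Theorem \ref{Thm=NonInjective}. So (1) implies (2).

For $J$ as above, $W_J\times W_{J^\perp}$ contains $\mathbb{Z}\times\mathbb{F}_2$ by the Tits alternative. So (3) implies (2). Finally, if (2) holds then the group von Neumann algebra $\cM_1$ is strongly solid by the first paragraph, and this gives (3).
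\end{proof}

\section{Absence of Cartan subalgebras}\label{Sect=Cartan}

\begin{lem}\label{Lem=Corner}
If $f\cM_qf\subseteq\cM_K$ for a non-zero projection $f$, then $K=S$.
\end{lem}
\begin{proof}
Let $s\in S\backslash K$. As $f\in\cM_K$ we have $fT_sf=\cE_K(fT_sf)=0$. The set $I=K\cap sKs$ consists of the elements of $K$ that commute with $s$. So \eqref{Eqn=DoubleCoset} gives
\[
\Vert fT_sf\Vert_2^2=\tau(\cE_K(T_sfT_s)f)=\tau(\cE_I(f)f)=\Vert\cE_I(f)\Vert_2^2>0,
\]
a contradiction.
\end{proof}

So if $\cP=p\cM_qp$ in Theorem A or in Lemma \ref{Lem=Control}, then $J\cup J^\perp=S$. In other words $J$ is a union of irreducible components.

\begin{proof}[Proof of Theorem B]
(1) If $W$ is amenable then $\cM_q$ is finite of type I, and so it has a Cartan subalgebra. Let $W$ be non-amenable, with non-amenable components $S_1,\ldots,S_l$. By Theorem \ref{Thm=NonInjective} there are non-zero central projections $z_i\in\cM_{S_i}$ such that $\cM_{S_i}z_i$ has no injective direct summand. Put $z=z_1\ldots z_l$.

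If $\cM_q$ has a Cartan subalgebra, then $\cM_qz$ has a Cartan subalgebra $\cA$. By Theorem A and Lemma \ref{Lem=Corner} we have $\cA\prec\cM_Jz$ inside $\cM_qz$, for a set $J$ with $S_i\subseteq J^\perp$ for some $i$. Passing to relative commutants reverses intertwining \cite[Lemma 3.5]{Vaes}. As $\cA$ is maximal abelian we get $\cM_{S_i}z\prec\cA$. This is impossible, because $\cM_{S_i}z\simeq\cM_{S_i}z_i$ is of type II$_1$.

(2) Let $p\cM_qp$ be non-injective and let $\cA\subseteq p\cM_qp$ be injective and regular. The set $J$ of Theorem A is a union of components with $J^\perp\neq\emptyset$, so $J=\emptyset$. Thus $\cA\prec\mathbb{C}$ and $\cA$ is not diffuse.

Now suppose that $p\cM_qp=\cP_1\votimes\cP_2$ with both algebras diffuse and, say, $\cP_2$ non-injective. Then $\cP_1$ is regular. By Lemmas \ref{Lem=Control} and \ref{Lem=Corner} a minimal $J$ with $\cP_1\prec\cM_J$ is empty or equal to $S$, and it is not empty since $\cP_1$ is diffuse. By Section \ref{Sect=Intertwining} there is therefore an abelian $\cA\subseteq\cP_1$ with $\cA\not\prec\cM_J$ for all $J\subsetneq S$. By Theorem A the algebra $\Nor_{p\cM_qp}(\cA)$ is injective. But it contains $\cP_2$, a contradiction.
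\end{proof}

For algebras that are not finite, a Cartan subalgebra is as usual required to be the range of a faithful normal conditional expectation.

\begin{proof}[Proof of Corollary D]
The group $G$ is second countable, and it is unimodular since it is generated by compact panel stabilizers. So $\cL(G)$ is semifinite. Let $p_B\in\cL(G)$ be the averaging projection of a chamber stabilizer $B$. Then $p_B\cL(G)p_B\simeq\cM_q$, where $q_s+1$ is the size of an $s$-panel; see \cite{RaumSkalski}, \cite{CLT}. By Theorem \ref{Thm=NonInjective} there is a non-zero projection $p\leq p_B$ such that $p\cL(G)p$ has no injective direct summand.

Suppose that $\cA\subseteq\cL(G)$ is a Cartan subalgebra. Being maximal abelian with expectation, it contains a non-zero finite projection below the central support of $p$. This projection can be halved repeatedly within $\cA$ \cite{Kadison}. After cutting by a central projection we find a non-zero projection $a\in\cA$ that is subequivalent to $p$. Then $\cA a$ is a diffuse Cartan subalgebra of $a\cL(G)a$, which is isomorphic to a non-injective corner of $\cM_q$. This contradicts Theorem B (2).
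\end{proof}

\end{document}
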